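\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\E{\mathbb{E}}
\newcommand\He{\mathbb{H}}
\newcommand\A{\mathcal{A}}
\newcommand\cR{\mathcal{R}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[The $L^1$ ergodic theorem fails on nilpotent groups]{Failure of the $L^1$ ergodic theorem for symmetric random walks on nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a symmetric probability measure on a group acting on a probability space. By theorems of Stein and Rota, the averages of a function $f \in L \log L$ against the convolution powers $\mu^{*2n}$ converge almost everywhere. Ornstein showed that the underlying operator theorem is false in $L^1$, and Tao adapted his example to spherical averages on the free group. We show that the same failure occurs on the discrete Heisenberg group. On every finitely generated nilpotent group that is not virtually abelian, the $L^1$ pointwise ergodic theorem fails for a generic symmetric $\mu$, in every free action. We find the exact moment threshold for symmetric generating measures on these groups: a finite second moment implies the $L^1$ theorem, and no weaker moment condition does. We also give a symmetric counterexample on every finitely generated linear or solvable group that is not virtually abelian.
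\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a countable group. By a \emph{$\Gamma$-system} we mean a standard probability space $(X,m)$ with a measure-preserving action of $\Gamma$. It is \emph{free} if almost every point has trivial stabiliser. A finite measure $\mu$ on $\Gamma$ is \emph{symmetric} if $\mu(g)=\mu(g^{-1})$ for all $g$, and \emph{generating} if its support generates $\Gamma$. We write $\|\mu\|$ for its total mass, and set
$$ \A_\mu f(x) := \sum_{g \in \Gamma} \mu(g) f(g^{-1}x). $$
If $\mu$ is a symmetric probability measure, then $\A_\mu$ is a self-adjoint Markov operator, and $\A_\mu^n = \A_{\mu^{*n}}$ averages over $n$ steps of the associated random walk. The results of Stein \cite{stein} and Rota \cite{rota} on such operators give an ergodic theorem that is valid for all groups (see also Oseledets \cite{oseledets}):

\begin{theorem}[Pointwise ergodic theorem]\label{pet}
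Let $\mu$ be a symmetric probability measure on $\Gamma$, and let $(X,m)$ be a $\Gamma$-system. If $|f| \log(2+|f|)$ is integrable, then $\A_\mu^{2n} f$ converges almost everywhere.
\end{theorem}

The basic question is whether integrability of $f$ is enough, as it is in Birkhoff's theorem. For general self-adjoint Markov operators it is not, by an example of Ornstein \cite{ornstein}. Tao \cite{tao} adapted that example to spherical averages on the free group, and Bowen and Burton \cite{bb} to ball averages on $\mathrm{PSL}_2(\R)$. Both papers build a special action by cutting and gluing, and both need the group to be non-amenable. Indeed, spherical averages do obey the weak-type $(1,1)$ maximal inequality on the free group itself \cite{naor}.

For an amenable group there is no such freedom, since a maximal inequality on the group transfers to all of its actions. Here the results on symmetric random walks have been positive. On $\Z$, the $L^1$ theorem was proved by Bellow, Jones and Rosenblatt \cite{bjr} for symmetric unimodal measures. Bellow and Calder\'on \cite{bc}, improving on Reinhold-Larsson \cite{reinhold}, proved it for centred strictly aperiodic measures with finite second moment. Wedrychowicz \cite{wed} and Cuny \cite{cuny} treated classes of measures with infinite variance. On groups of polynomial growth, the finitely supported case follows from the Gaussian bounds of Hebisch and Saloff-Coste \cite{hsc}. Fujiwara \cite{fujiwara} has shown that the weak-type inequality fails for ball averages on some solvable groups of exponential growth, but those averages are not covered by Theorem \ref{pet}. To our knowledge, no symmetric random walk on an amenable group was known to violate the $L^1$ theorem.

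We show that such walks exist on the Heisenberg group, and are typical there. Let $\Gamma$ be finitely generated, with word length $|g|$, and let $\phi \colon [0,\infty) \to [1,\infty)$ be non-decreasing. Let $\mathcal{P}_\phi$ be the set of symmetric probability measures with $\sum_g \phi(|g|) \mu(g) < \infty$, equipped with the complete metric $\sum_g \phi(|g|) |\mu(g)-\mu'(g)|$.

\begin{theorem}[Counterexample]\label{main}
Let $\Gamma$ be a finitely generated nilpotent group that is not virtually abelian, and suppose that
$$\liminf_{r \to \infty} \phi(r)/r^2 = 0.$$
Then there is a dense $G_\delta$ set of fully supported $\mu \in \mathcal{P}_\phi$ with the following property. In every free $\Gamma$-system there is a non-negative $f \in L^1$ with $\sup_n \A_\mu^{2n} f = \infty$ almost everywhere.
\end{theorem}

For instance, $\mu$ may have finite moments of all orders less than $2$. The condition on $\phi$ is exactly the right one, because of the following non-commutative form of the Bellow--Calder\'on theorem.

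\begin{theorem}[Finite second moment]\label{second}
Let $\Gamma$ be a finitely generated group of polynomial growth, and let $\mu$ be a symmetric generating probability measure with $\sum_g |g|^2 \mu(g) < \infty$. Then in every $\Gamma$-system the operator $f \mapsto \sup_n |\A_\mu^n f|$ is of weak type $(1,1)$, and $\A_\mu^{2n} f$ converges almost everywhere for all $f \in L^1$.
\end{theorem}

Combining Theorem \ref{main} with a second construction for affine groups, we obtain:

\begin{theorem}[Linear and solvable groups]\label{linear}
Let $\Gamma$ be a finitely generated group that is linear over some field or virtually solvable. If $\Gamma$ is not virtually abelian, then there are a symmetric probability measure $\mu$ on $\Gamma$, a $\Gamma$-system, and an $f \in L^1$ with $\sup_n \A_\mu^{2n} f = \infty$ almost everywhere.
\end{theorem}

The measure in Theorem \ref{linear} need not be generating. We do not settle the virtually abelian case, and in particular the case of a general symmetric measure on $\Z$.

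The outer layer of our construction is the hierarchy of time delays used in \cite{ornstein} and \cite{tao}. It calls for a two-valued variable which, for suitable initial data, has a prescribed value at a prescribed time and is random immediately afterwards. On the free group one can arrange this by designing the action. On the Heisenberg group the central limit theorem initially gives much less, namely a Gaussian variable whose mean is shifted at a prescribed time. The new point is that this shift can be made an \emph{arbitrary function of the current state of the system already built}, while keeping the walk symmetric and the group two-step nilpotent. This rests on a piece of linear algebra in the Schr\"odinger representation (Proposition \ref{read}). Repeating the step lets us steer a discretised Brownian motion by an adapted drift, and the sign of its endpoint is the required variable.

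\section{Initial reductions}

For a probability measure $\mu$ on $\Gamma$, let $C(\mu) \in [0,\infty]$ be the least $C$ such that
\begin{equation}\label{weak}
\# \{ g \in \Gamma : \sup_{n \geq 1} \mu^{*n} * f(g) > 1 \} \leq C \|f\|_1
\end{equation}
for all non-negative $f \in \ell^1(\Gamma)$. We will use Calder\'on's transference principle \cite{calderon}, \cite{cw}: if $\Gamma$ is amenable and a countable family of probability measures obeys \eqref{weak} in place of the $\mu^{*n}$, then the corresponding inequality holds, with the same constant, for every measure-preserving action on a $\sigma$-finite space. In the other direction we have a standard randomisation argument.

\begin{lemma}\label{diverge}
If $C(\mu)=\infty$, then in every free $\Gamma$-system there is a non-negative $F \in L^1$ with $\sup_n \A_\mu^{2n} F = \infty$ almost everywhere.
\end{lemma}

\begin{proof}
Let $k \geq 1$. Choose $f \geq 0$ and a non-empty finite $E \subset \Gamma$ such that $\sup_n \mu^{*n} * f > 1$ on $E$ and $\# E \geq 4^k \|f\|_1$. Note that $\|f\|_1 > 1$. By freeness, we can partition $X$ into finitely many cells so that, for $x$ outside a set of measure $e^{-k}$, the points $g^{-1}x$ with $g \in E$ lie in distinct cells.

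Let $B$ be a random union of cells, each included independently with probability $k/\# E$. Then $\E\, m(B) = k/\# E$ and $\E\, m(X \setminus EB) \leq 2e^{-k}$. Hence some choice has $m(B) \leq 3k/\# E$ and $m(X \setminus EB) \leq 6e^{-k}$. The function $F_k := \sum_g f(g) 1_{gB}$ has norm at most $3k4^{-k}$, and
$$\A_\mu^n F_k = \sum_g (\mu^{*n} * f)(g) 1_{gB},$$
so $\sup_n \A_\mu^n F_k > 1$ on $EB$. By the Borel--Cantelli lemma, the integrable function $F' := \sum_k kF_k$ has $\sup_n \A_\mu^n F' = \infty$ almost everywhere. Take $F := F' + \A_\mu F'$.
\end{proof}

The condition $C(\mu) > K$ is witnessed by one function and finitely many strict inequalities, so it defines an open subset of $\mathcal{P}_\phi$. The finitely supported measures are dense in $\mathcal{P}_\phi$, and the fully supported ones form a dense $G_\delta$. By Baire's theorem, Theorem \ref{main} therefore reduces to

\begin{proposition}\label{dense}
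Let $\Gamma, \phi$ be as in Theorem \ref{main}, and let $K>0$. Every finitely supported $\mu \in \mathcal{P}_\phi$ is a limit in $\mathcal{P}_\phi$ of measures $\mu'$ with $C(\mu') > K$.
\end{proposition}

We deduce this from a statement about finite groups. For $Q \geq 1$, let $\He_Q$ be the group of maps
$$ (n,w) \mapsto (n+a,\ w+bn+c), \qquad a,b,c \in \Z/Q\Z, $$
of the set $X = (\Z/Q\Z)^2$, which we give the uniform probability measure $m$. This group is a quotient of the discrete Heisenberg group. A \emph{model} is a pair $(Q,\nu)$, where $\nu$ is a finite symmetric measure on $\He_Q$. Its semigroup is
$$ P_t := \exp\big( t (\A_\nu - \|\nu\| I) \big), $$
which describes the Markov process on $X$ that applies each $g$ at rate $\nu(g)$. A \emph{density} is a non-negative function of mean one.

\begin{theorem}[Quantitative counterexample]\label{quant}
For every $K>0$ there are a model, a density $f$, and a finite set $\mathcal{T} \subset (0,\infty)$ such that
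$$m\big( \max_{t \in \mathcal{T}} P_t f > K \big) > 1/4.$$
\end{theorem}

\begin{proof}[Proof of Proposition \ref{dense}, assuming Theorem \ref{quant}]
As in Doeblin's construction of universal laws, we hide a compound Poisson process in the tail of the measure.

The quotient of $\Gamma$ by its finite torsion subgroup is non-abelian. Let $N$ be its real Mal'cev completion, let $G := N/[N,[N,N]]$, and let $\rho \colon \Gamma \to G$ be the natural map. The group $G$ is non-abelian and $\rho(\Gamma)$ is Zariski dense, so there are $x,y \in \Gamma$ whose images do not commute. These images generate a discrete copy $\Delta \subset G$ of the discrete Heisenberg group.

Split the Lie algebra of $G$ as $\mathfrak{v} \oplus [\mathfrak{g},\mathfrak{g}]$, with $\log \rho(x), \log \rho(y) \in \mathfrak{v}$. For a positive integer $R$, let $\rho_R$ be $\rho$ followed by the automorphism that multiplies the two summands by $R^{-1}$ and $R^{-2}$. Then $\rho_R(x^R)=\rho(x)$ and $\rho_R(y^R)=\rho(y)$. The two components of $\log \rho(g)$ are $O(|g|)$ and $O(|g|^2)$, so $\rho_R(g) \to 1$ whenever $|g|/R \to 0$.

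Apply Theorem \ref{quant} with $4K$ in place of $K$. Lift $\nu$ to a finitely supported symmetric measure on $\Delta$, still called $\nu$, and put $p_t := e^{-t\|\nu\|} \sum_{r \geq 0} t^r \nu^{*r}/r!$. By transference, there is a non-negative $f \in \ell^1(\Delta)$ with
$$\#\{ \max_{t \in \mathcal{T}} p_t * f > 1\} > K \|f\|_1.$$
Take a small neighbourhood $U$ of $1 \in G$ whose translates $hU$, $h \in \Delta$, are disjoint. For $F := \sum_h f(h) 1_{hU}$ we get, with respect to Haar measure,
\begin{equation}\label{onG}
\big| \{ \max_{t \in \mathcal{T}} p_t * F > 1 \} \big| > K \|F\|_{L^1(G)}.
\end{equation}
If probability measures $p$ converge weakly to $p_t$, then $p*F \to p_t * F$ in $L^1(G)$. So \eqref{onG} survives small weak perturbations of the $p_t$.

Write each element of the support of $\nu$ as a word in $\rho(x),\rho(y)$, using inverse words for inverse elements, and substitute $x^R,y^R$ into these words. This gives a symmetric measure $\nu_R$ on $\Gamma$ which $\rho_R$ maps to $\nu$. It is supported in $\{|g| \leq C_0R\}$, with $C_0$ independent of $R$. By the hypothesis on $\phi$, we may send integers $R,n$ to infinity in such a way that $\phi(C_0R)/n \to 0$ and $n/R^2 \to 0$. Then
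$$ \mu' := \Big(1 - \frac{\|\nu\|}{n}\Big) \mu + \frac{1}{n} \nu_R $$
converges to $\mu$ in $\mathcal{P}_\phi$.

Among $\lfloor tn \rfloor$ steps of the $\mu'$-walk, the number taken from $\nu_R$ is asymptotically Poisson with mean $t\|\nu\|$. Each intervening stretch of $\mu$-steps has word length $O(\sqrt{n}) = o(R)$ in probability (by \cite{hsc}, or Lemma \ref{tail} below). Hence the image of $(\mu')^{*\lfloor tn \rfloor}$ under $\rho_R$ converges weakly to $p_t$. By \eqref{onG}, the action of $\Gamma$ on $G$ through $\rho_R$ eventually violates the maximal inequality for $\mu'$ with constant $K$. Transference now gives $C(\mu')>K$.
\end{proof}

We next isolate the version of Ornstein's hierarchy that we need. Order $\{0,1\}^k$ lexicographically, and let $j(a,b)$ be the length of the longest common prefix of $a$ and $b$. Let $P_t$ be a Markov semigroup preserving a probability space $(X,m)$. A \emph{$(k,\eps)$-pattern} consists of a measurable map $\pi \colon X \to \{0,1\}^k$, together with densities $f_a$ and strictly increasing positive times $t_a$ indexed by $a \in \{0,1\}^k$, such that
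\begin{equation}\label{pattern}
\| P_{t_b} f_a - u_{a,j(a,b)} \|_1 \leq \eps \qquad \text{whenever } a \leq b.
\end{equation}
Here $u_{a,j}$ is $2^j$ times the indicator of the set where $\pi$ agrees with $a$ in the first $j$ letters. Thus $f_a$ arrives in the cell $\{\pi=a\}$ at time $t_a$, and then forgets the letters of $a$ from last to first.

\begin{lemma}\label{large}
Given a $(k,\eps)$-pattern with $\eps \leq 2^{-k}/10$, the density $f := 2^{-k} \sum_a f_a$ obeys $m( \max_b P_{t_b} f > k/4 ) > 1/4$.
\end{lemma}

\begin{proof}
The case $a=b$ of \eqref{pattern} gives $m(\pi=b) \geq (1-\eps)2^{-k}$. So $\pi(x)$ has at least $k/2$ ones on a set of measure at least $0.45$. The function
$$e := 2^{-k} \sum_{a,b:\ a \leq b} |P_{t_b} f_a - u_{a,j(a,b)}|$$
has mean at most $0.1$, so $e<1$ outside a set of measure $0.1$. For fixed $b$ and $0 \leq j<k$, there are $2^{k-j-1} b_{j+1}$ words $a<b$ with $j(a,b)=j$. If $\pi(x)=b$, we therefore have
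$$ P_{t_b} f(x) \geq 2^{-k} \sum_{a \leq b} 2^{j(a,b)} - e(x) = 1 + \frac{b_1+\dots+b_k}{2} - e(x), $$
and the claim follows.
\end{proof}

Theorem \ref{quant} is thus a consequence of

\begin{theorem}[Existence of patterns]\label{exist}
For all $k \geq 0$ and $\eps>0$, some model has a $(k,\eps)$-pattern.
\end{theorem}

\section{The iteration step}

If $R$ is coprime to $Q$, the Chinese remainder theorem identifies $\He_{QR}$ with $\He_Q \times \He_R$, acting on $X \times Y$ with $Y = (\Z/R\Z)^2$. We regard functions on $X$ or $Y$ as functions on $X \times Y$. A model $(QR,\nu')$ is an \emph{extension} of $(Q,\nu)$ if its semigroup $P'_t$ agrees with $P_t$ on functions on $X$.

In the next two propositions we are given a model on $X$, finitely many densities $f_i$, times $t_i>0$, and a number $\eps>0$.

\begin{proposition}[Splitting]\label{split}
Let $e_i \in \{0,1\}$. Then there are an extension on $X \times Y$, a partition $Y = Y_0 \cup Y_1$, and densities $f'_i$ on $X \times Y$ such that
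\begin{itemize}
\item[(a)] $\| P'_{t_i} f'_i - 2 (P_{t_i} f_i) 1_{Y_{e_i}} \|_1 \leq \eps$;
\item[(b)] $\| P'_t f'_i - P_t f_i \|_1 \leq \eps$ for all $t \geq t_i+\eps$.
\end{itemize}
\end{proposition}

\begin{proposition}[Tilting]\label{tilt}
Let $\theta_i \colon X \to \R$ be arbitrary functions. Then there are an extension on $X \times Y$, a function $Z \colon Y \to \R$, and densities $f'_i$ on $X \times Y$ such that
\begin{itemize}
\item[(i)] $| \int_Y e^{\theta Z - \theta^2/2} - 1 | \leq \eps$ for all real $|\theta| \leq 1/\eps$;
\item[(ii)] $\| P'_{t_i} f'_i - (P_{t_i} f_i) e^{\theta_i Z - \theta_i^2/2} \|_1 \leq \eps$;
\item[(iii)] $\| P'_t f'_i - P_t f_i \|_1 \leq \eps$ for all $t \geq t_i+\eps$.
\end{itemize}
\end{proposition}

Proposition \ref{tilt} is proved in the next section. Here we derive everything else from it.

\begin{proof}[Proof of Proposition \ref{split}]
Let $(B_s)$ be a standard Brownian motion. Choose a smooth function $h$, bounded away from zero and with bounded derivatives, such that $h(z)+h(-z)=2$ and $\E |h(B_1) - 2 \cdot 1_{B_1>0}| \leq \eps/4$. The function $\vartheta(s,z) := \partial_z \log \E\, h(z+B_{1-s})$ is bounded and continuous, and It\^o's formula gives
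$$ h(B_1) = \exp\Big( \int_0^1 \vartheta(s,B_s)\, dB_s - \frac12 \int_0^1 \vartheta(s,B_s)^2\, ds \Big). $$
Replace both integrals by left Riemann sums with $n$ equal steps. The resulting exponentials have mean one and converge to $h(B_1)$ in probability, hence in $L^1$. So for some $n$ there are bounded continuous functions $\vartheta_l = \vartheta_l(z_1,\dots,z_{l-1})$ for which $D(z) := \prod_{l=1}^n e^{\vartheta_l z_l - \vartheta_l^2/2}$ satisfies
\begin{equation}\label{gauss}
\E \big| D(z) - 2 \cdot 1_{z_1+\dots+z_n>0} \big| \leq \eps/2,
\end{equation}
where $z$ is a standard Gaussian vector in $\R^n$.

Put $\varsigma_i := 2e_i-1$, and apply Proposition \ref{tilt} $n$ times in succession, with a small error $\eta$. The $l$-th application produces a function $Z_l$, and uses
$$\theta_i := \varsigma_i \vartheta_l(\varsigma_i Z_1,\dots,\varsigma_i Z_{l-1}).$$
By (i), if $\eta$ is small then multiplication by $e^{\theta_i Z_l - \theta_i^2/2}$ at most doubles the $L^1$ norm of a function of the earlier variables. Writing $\vec Z = (Z_1,\dots,Z_n)$, the final densities therefore obey
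$$ \| P'_{t_i} f'_i - (P_{t_i} f_i) D(\varsigma_i \vec Z) \|_1 \leq 2^n \eta, $$
as well as $\| P'_t f'_i - P_t f_i \|_1 \leq n\eta$ for $t \geq t_i+\eta$.

Let $Y_1 := \{Z_1+\dots+Z_n>0\}$, and let $Y_0$ be its complement. The $Z_l$ are independent. By (i), they converge in law to standard Gaussians as $\eta \to 0$, and each exponential moment stays bounded. Since $D$ is continuous and grows at most exponentially, $\| D(\varsigma_i \vec Z) - 2 \cdot 1_{Y_{e_i}} \|_1$ converges to the left-hand side of \eqref{gauss}. Both claims follow for $\eta$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
For $k=0$ take $Q=1$. Suppose now that a model has a $(k,\eps/5)$-pattern. Choose $\eta>0$ so that $\|P_\eta - I\|_{L^1 \to L^1} \leq \eps/5$ and the times $t_a$ are more than $2\eta$ apart. For $e \in \{0,1\}$, give the word $ae$ the density $f_a$, the time $t_{ae} := t_a + e\eta$, and the label $e$. Apply Proposition \ref{split} to these data with error $\min(\eps/5,\eta)$, and append to $\pi$ the letter $e$ on $X \times Y_e$.

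We check \eqref{pattern}. If $ae < be'$, then $a \leq b$, $j(ae,be')=j(a,b)$ and $t_{be'} \geq t_{ae}+\eta$. By (b), consecutive terms in the list
$$ P'_{t_{be'}} f'_{ae}, \quad P_{t_{be'}} f_a, \quad P_{t_b} f_a, \quad u_{a,j(a,b)} $$
differ by at most $\eps/5$ in $L^1$. For the diagonal case, $P_{t_{ae}} f_a$ is within $2\eps/5$ of $u_{a,k}$. By (a), $P'_{t_{ae}} f'_{ae}$ is then within $\eps/5 + 4\eps/5$ of $2 u_{a,k} 1_{Y_e} = u_{ae,k+1}$.
\end{proof}

\section{The tilting construction}

Fix the data of Proposition \ref{tilt}. Adding mass at the identity if necessary, write
$$\nu = \sum_{j=1}^d \nu_j (\delta_{g_j} + \delta_{g_{-j}})$$
with $d \geq 1$ and $g_{-j} := g_j^{-1}$. The process on $X$ is driven by independent Poisson clocks, one of rate $\nu_{|j|}$ for each $1 \leq |j| \leq d$. Its \emph{history} $\gamma$ on $[0,t]$ is the list of times $0<s_1<\dots<s_r<t$ at which a clock rings, together with the indices $j_1,\dots,j_r$ of those clocks. It moves a point $y \in X$ to $\gamma y := g_{j_r} \cdots g_{j_1} y$.

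Given operators $L$ and $A_j$ on a real Hilbert space, we set
\begin{equation}\label{mgamma}
M_\gamma := e^{(t-s_r)L} A_{j_r} e^{(s_r-s_{r-1})L} \cdots A_{j_1} e^{s_1 L}.
\end{equation}
Let $S\psi(n) := \psi(n-1)$ be the shift on $\ell^2(\Z)$.

\begin{proposition}[Reading the history]\label{read}
Let $\eta>0$. There exist
\begin{itemize}
\item integers $a_j$ with $a_{-j}=-a_j$;
\item a negative semi-definite operator $L = B - \lambda I$ on $\ell^2(\Z)$, where $\lambda>0$ and $B$ is a real symmetric matrix with finitely many non-zero entries;
\item finitely supported real vectors $v$ and $b_{i,y}$ ($y \in X$), with $\|v\|=1$,
\end{itemize}
with the following property. Take $A_j = S^{a_j}$ in \eqref{mgamma}. Then for each $i$ and $y$, the history $\gamma$ on $[0,t_i]$ satisfies
\begin{equation}\label{output}
\| M_\gamma b_{i,y} - \theta_i(\gamma y) v \| \leq \eta
\end{equation}
with probability at least $1-\eta$.
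\end{proposition}

Non-commutativity is essential here: if $L$ commuted with $S$, the norm of $M_\gamma b_{i,y}$ would not depend on $\gamma$.

The idea is to keep track of the current point of $X$ in several registers, and to write the corresponding value of $\theta_i$ onto $v$ at each jump. The registers start out very large, decay at different rates, and are negligible at time $t_i$. Their contributions to $v$ cancel down to the right size, by the following lemma.

\begin{lemma}\label{approx}
Let $\beta,\zeta>0$, $0<\delta<T$, and let $r_0$ be a natural number. There are finitely many triples $(c_l,\beta_l,k_l)$ with $c_l \in \R$, $0<\beta_l \leq \beta$ and $k_l \geq 0$, such that $\sum_l |c_l| \leq \zeta$ and
$$ \Big| \sum_l c_l \beta_l^r e^{k_l s} - 1 \Big| \leq \zeta \qquad \text{for } r=0,\dots,r_0 \text{ and } \delta \leq s \leq T. $$
\end{lemma}

\begin{proof}
Fix distinct $\beta_0,\dots,\beta_{r_0} \in (0,\beta]$. By Lagrange interpolation there are reals $d_u$ with $\sum_u d_u \beta_u^r = 1$ for $0 \leq r \leq r_0$. Let $\zeta'>0$. By Runge's theorem there is a polynomial $\sum_k p_k z^k$ that is within $\zeta'$ of $0$ on the disc $|z| \leq e^{\delta/2}$, and within $\zeta'$ of $1$ on the interval $[e^\delta,e^T]$. By symmetry we may take the $p_k$ real. Cauchy's estimates give $|p_k| \leq \zeta' e^{-k\delta/2}$. The triples $(d_u p_k, \beta_u, k)$ work when $\zeta'$ is small.
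\end{proof}

\begin{proof}[Proof of Proposition \ref{read}]
We first solve the problem with small matrices in place of the shifts, and then pass to shifts by a dilation.

\emph{Step 1.} Let $T := \max_i t_i$. Choose $r_0$ and $0<\delta<\min_i t_i$ so that, for each $i$, with probability at least $1-\eta/2$ the history on $[0,t_i]$ has at most $r_0$ jumps and none after time $t_i-\delta$. Call such histories \emph{regular}. Apply Lemma \ref{approx} with $\beta = 1/(4d)$ and a small $\zeta$. Implied constants in this step do not depend on $\zeta$.

Let $W$ be the finite-dimensional real Hilbert space with an orthonormal basis consisting of $v$ and vectors $e_{i,l,x}$, $x \in X$. Define
$$ L e_{i,l,x} := -k_l e_{i,l,x}, \qquad T_j e_{i,l,x} := \beta_l e_{i,l,g_j x}, \qquad Lv = T_j v := 0, $$
and
$$ \omega_j := \sum_{i,l,x} |c_l|^{1/2} \theta_i(g_j x) e_{i,l,x}, \qquad A_j \xi := T_j \xi + \langle \xi,\omega_j \rangle v + \langle \xi,v \rangle \omega_{-j}. $$
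Then $A_j^* = A_{-j}$. We have $\|\omega_j\| = O(\zeta^{1/2})$, so $\|A_j\| \leq 1/(2d)$ for small $\zeta$. In particular every factor in \eqref{mgamma} is a contraction. Set
$$ b_{i,y} := \theta_i(y) v + \sum_l \sgn(c_l) |c_l|^{1/2} e^{k_l t_i} e_{i,l,y}. $$

Fix a regular history, and write $x_r := g_{j_r} \cdots g_{j_1} y$. Suppose first that the term $\langle \xi,v \rangle \omega_{-j}$ is omitted from $A_j$. By induction, at a time $s$ by which $r \geq 1$ jumps have occurred, the vector $b_{i,y}$ has evolved to
$$ \Big( \sum_l c_l \beta_l^{r-1} e^{k_l(t_i-s_r)} \Big) \theta_i(x_r) v + \sum_l \sgn(c_l) |c_l|^{1/2} \beta_l^r e^{k_l(t_i-s)} e_{i,l,x_r}. $$
For $r=0$ the same formula holds with the expression in parentheses replaced by $1$. By Lemma \ref{approx}, that expression is always within $\zeta$ of $1$. At $s=t_i$ the second sum has norm at most $\zeta^{1/2}$.

The coefficient of $v$ stays bounded along this trajectory, so each omitted term has norm $O(\zeta^{1/2})$. The true evolution differs from this trajectory by at most $r_0$ such terms, each propagated by the true contractions. Hence the left-hand side of \eqref{output} is $O(\zeta^{1/2})$ for all regular histories. We fix $\zeta$ so that it is at most $\eta/2$.

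\emph{Step 2.} Since $\|A_j\| \leq 1/(2d)$, we can form the square root
$$D := \Big(\frac12 I - 2d \sum_{j=1}^d A_j A_j^*\Big)^{1/2}.$$
Define an isometry $V \colon W \to \ell^2(\Z;W)$ by
$$ V\xi(0) := D\xi, \qquad V\xi(3dj) := (2d)^{-1/2} \xi, \qquad V\xi(3dj+j) := (2d)^{1/2} A_j^* \xi $$
for $1 \leq j \leq d$, with $V\xi$ vanishing elsewhere. The only two of these sites at distance $j$ are $3dj$ and $3dj+j$. It follows that $V^* S^j V = A_j$ for $1 \leq j \leq d$, and by taking adjoints the same holds for $-d \leq j \leq -1$. Identify $\ell^2(\Z;W)$ with $\ell^2(\Z)$ using consecutive blocks of length $\dim W$. The shift by $j$ then becomes $S^{a_j}$, where $a_j := j \dim W$.

For $\lambda>0$, the operator
$$ L_\lambda := VLV^* - \lambda(I-VV^*) = V(L+\lambda I)V^* - \lambda I $$
has the required form, and $e^{sL_\lambda} \to V e^{sL} V^*$ as $\lambda \to \infty$ for each $s>0$. So for each history, the product \eqref{mgamma} formed from $L_\lambda$ and the $S^{a_j}$ converges to $V M_\gamma V^*$, with $M_\gamma$ as in Step 1. The proposition follows on taking $\lambda$ large, with the vectors $Vv$ and $Vb_{i,y}$.
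\end{proof}

\begin{proof}[Proof of Proposition \ref{tilt}]
Let $0<\eta<1$ be small, depending on $\eps$ and $\max_i \|\theta_i\|_\infty$, and apply Proposition \ref{read}. Choose $\Lambda>0$ with
$$ e^{-\Lambda \eps} \leq \eta, \qquad \lambda+\Lambda \geq 2 \sum_{n,n'} |B_{n,n'}|. $$
Choose $r_1$ so that the history on $[0,\max_i t_i+\eps]$ has at most $r_1$ jumps with probability at least $1-\eta$. There is a finite interval $J \subset \Z$ which supports $v$, the rows and columns of $B$, and all vectors into which the $b_{i,y}$ evolve along such histories. Below, $p$ denotes an odd prime larger than $Q$ and $\# J$. We may then view $J$ as a subset of $\Z/p\Z$.

\emph{One prime.} For $\psi \colon \Z/p\Z \to \R$, define a function on $(\Z/p\Z)^2$ by
$$ F_p[\psi](n,w) := \psi(n) \cos(2\pi w/p). $$
It has mean zero, and the mean of $F_p[\psi] F_p[\psi']$ is $\langle \psi,\psi' \rangle/(2p)$. For $n_0,n_1 \in \Z/p\Z$, let $\kappa^\pm_{n_0,n_1}$ be the law of the element
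$$ (n,w) \mapsto (n+n_1-n_0,\ w + b(n-n_0) + c) $$
of $\He_p$, where $b$ is uniform and $c$ is independent with law $(1 \pm \cos(2\pi c/p))/p$. The inverse element has law $\kappa^\pm_{n_1,n_0}$. Averaging over $b$ and $c$, we find that
$$ \A_{\kappa^\pm_{n_0,n_1}} F_p[\psi] = \pm \tfrac12 \psi(n_0) F_p[\delta_{n_1}]. $$
The uniform measure on the centre of $\He_p$ annihilates $F_p[\psi]$. Add to
$$\sum_{n_0,n_1} 2|B_{n_1,n_0}|\, \kappa^{\sgn B_{n_1,n_0}}_{n_0,n_1}$$
the multiple of this uniform measure that brings the total mass up to $\lambda+\Lambda$. We obtain a symmetric measure $\kappa_p$ on $\He_p$ with
\begin{equation}\label{gen}
(\A_{\kappa_p} - \|\kappa_p\| I) F_p[\psi] = F_p[(L - \Lambda I)\psi].
\end{equation}

\emph{Many primes.} Let $\sigma>0$ be a parameter that tends to zero, with everything above fixed. As $\sum_p 1/p$ diverges, there is a finite set $\mathcal{S}$ of such primes with
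$$1 \leq \sum_{p \in \mathcal{S}} \frac{\sigma^2}{2p} \leq 1+\sigma^2.$$
On $Y := \prod_{p \in \mathcal{S}} (\Z/p\Z)^2$ define, for $\psi$ supported in $J$,
$$ \Pi[\psi] := \prod_{p \in \mathcal{S}} (1+\sigma F_p[\psi]), \qquad Z := \sigma \sum_{p \in \mathcal{S}} F_p[v]. $$
For bounded $\psi$ and small $\sigma$, the function $\Pi[\psi]$ is a density. By independence, $\int \Pi[\psi] \Pi[\psi'] \to e^{\langle \psi,\psi' \rangle}$, and so
\begin{equation}\label{close}
\| \Pi[\psi] - \Pi[\psi'] \|_2^2 \to e^{\|\psi\|^2} - 2e^{\langle \psi,\psi' \rangle} + e^{\|\psi'\|^2}
\end{equation}
uniformly for bounded $\psi,\psi'$.

The summands of $Z$ are independent, centred and bounded by $\sigma$, and their total variance tends to $1$. Taylor expansion of each factor gives $\int e^{\theta Z} \to e^{\theta^2/2}$ and $\int \Pi[\theta v] e^{\theta Z} \to e^{3\theta^2/2}$, uniformly for bounded $\theta$. This proves (i). Expanding the square, it also shows that
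\begin{equation}\label{clt}
\| \Pi[\theta v] - e^{\theta Z - \theta^2/2} \|_2 \to 0
\end{equation}
uniformly for bounded $\theta$.

\emph{The extension.} We let the process on $X \times Y$ have two kinds of jumps. At rate $\nu_{|j|}$, it applies $g_j$ to $X$ and simultaneously applies $(n,w) \mapsto (n+a_j,w)$ to every factor of $Y$. Independently, for each $p \in \mathcal{S}$, it applies elements of $\He_p$ to the $p$-th factor alone, at the rates given by $\kappa_p$. Since $a_{-j}=-a_j$, the jump measure is symmetric, and we have an extension of the given model. For small $\sigma$, we may define densities by
$$ f'_i(y,\cdot) := f_i(y)\, \Pi[ e^{\Lambda t_i} b_{i,y} ]. $$

Start the process with density $f'_i$, and condition on the initial point $y \in X$ and on the history $\gamma$ of the jumps of the first kind on $[0,t]$, where $t \leq t_i+\eps$. The $X$-coordinate at time $t$ is then $\gamma y$, and the factors of $Y$ evolve independently. If $\gamma$ has at most $r_1$ jumps, then by \eqref{gen} the $Y$-coordinate has conditional density
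$$ \Pi[ e^{\Lambda(t_i-t)} M_\gamma b_{i,y} ]. $$

Take $t=t_i$. Outside an event of probability $2\eta$, \eqref{output}, \eqref{close} and \eqref{clt} show that this density is within $O(\eta^{1/2})+o(1)$ in $L^1(Y)$ of $\exp(\theta_i(\gamma y) Z - \theta_i(\gamma y)^2/2)$. The implied constant depends only on $\max_i \|\theta_i\|_\infty$. On the exceptional event the $L^1(Y)$ distance is at most $2+o(1)$. As $\gamma y$ has density $P_{t_i} f_i$, averaging over $y$ and $\gamma$ gives (ii).

Now take $t=t_i+\eps$. The factors of \eqref{mgamma} are contractions, so outside an event of probability $2\eta$ the vector $e^{-\Lambda\eps} M_\gamma b_{i,y}$ has norm $O(\eta)$. Comparing with $\Pi[0]=1$ gives (iii) for this $t$. For larger $t$, apply the $L^1$ contraction $P'_{t-t_i-\eps}$.
\end{proof}

This establishes Theorem \ref{exist}, and with it Theorem \ref{main}.

\section{Linear and solvable groups}

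For affine groups a more direct form of Ornstein's time delay is available, because their jumps can be switched off on an arbitrary set.

\begin{proposition}\label{affine}
Let $\cR$ be a countable integral domain, and let $\alpha \in \cR$ be a unit of infinite order. Let $\Gamma = \cR \rtimes \langle \tau \rangle$, where $\tau$ acts by multiplication by $\alpha$. Then $C(\mu)=\infty$ for a dense $G_\delta$ set of symmetric probability measures $\mu$, in the $\ell^1$ metric.
\end{proposition}

\begin{proof}
Fix $k$ and a finitely supported symmetric probability measure $\mu$. By Baire's theorem, it suffices to find symmetric probability measures $\mu'$ arbitrarily close to $\mu$ with $C(\mu') \geq k/64$.

Let $\Omega := \R/\Z$ if $\cR$ has characteristic zero. In characteristic $p$, let $\Omega := (\Z/p\Z)^N$ with $N$ large depending on $k$.

\emph{Step 1: a delayed semigroup.} Split $\Omega$ into two sets of nearly equal measure. This defines a map $\pi \colon \Omega^k \to \{0,1\}^k$. Let $h_a$ be the density proportional to $1_{\pi=a}$, and let $E_l$ be the average over the $l$-th coordinate. For large $\Theta$, put
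$$ \lambda_l := \Theta^{2l+1}, \qquad \mathcal{L}_0 := \sum_{l=1}^k \lambda_l (E_l-I), \qquad t_a := \frac12 + \sum_{l=1}^k a_l \Theta^{-2l}. $$
If $a<b$ and $j=j(a,b)$, then $t_b-t_a$ is asymptotic to $\Theta^{-2j-2}$. With high probability, the coordinates resampled during such a time are exactly those with $l>j$. So we can make $e^{(t_b-t_a)\mathcal{L}_0} h_a$ as close to $u_{a,j(a,b)}$ as we wish, for all $a \leq b$.

Next let $Q$ be a product of $d$ distinct primes $p_1,\dots,p_d > d^2$. Consider the symmetric walk on $\Z/Q\Z = \prod_i \Z/p_i\Z$ that resamples each coordinate at rate $\log d$. Lift its jump measure to a finitely supported symmetric measure $\nu$ on $\Z$. Let $\mathcal{C} \subset \Z/Q\Z$ be the set of points having a zero coordinate.

Started at $0$, the walk stays in $\mathcal{C}$ until every coordinate has been resampled, and it is uniformly distributed from then on. As $d \to \infty$, the time at which this happens tends to $1$ in probability. The probability of meeting $\mathcal{C}$ during the following unit of time is at most $(1+\log d)/d$.

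On $\Z/Q\Z \times \Omega^k$, let $P_t := e^{t\mathcal{L}}$, where
$$ \mathcal{L} f(j,w) := \sum_z \nu(z) \big( f(j+z,w)-f(j,w) \big) + 1_{j \notin \mathcal{C}}\, \mathcal{L}_0 f(j,w). $$
For small $\delta>0$, let $f_a$ be the product of $h_a$ with the density at time $1+\delta-t_a$ of the walk started at $0$. Run the process from $f_a$. With probability $1 - O_{k,\Theta}(\delta) - o(1)$ as $d \to \infty$, the coordinate $j$ lies in $\mathcal{C}$ up to time $t_a-2\delta$, no resampling of $w$ is attempted during $[t_a-2\delta,t_a]$, and $j$ avoids $\mathcal{C}$ during $[t_a,1]$. So for $a \leq b$, the density $P_{t_b} f_a$ is close in $L^1$ to $e^{(t_b-t_a)\mathcal{L}_0} h_a$.

We thus have a pattern with arbitrarily small error. Lemma \ref{large} gives a density $f$ with $m(\max_b P_{t_b} f > k/4)>1/4$, and by approximation we may take $f$ continuous. For all large $n$, we then have
\begin{equation}\label{disc}
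m\Big( \max_{1 \leq s \leq n} (I+\mathcal{L}/n)^s f > k/4 \Big) > 1/4.
\end{equation}

\emph{Step 2: switching off the jumps.} Each homomorphism $\chi \colon \cR \to \Omega^k$ defines a measure-preserving action of $\Gamma$ on $\Z \times \Omega^k$ by
$$ \tau(x,w) := (x+1,w), \qquad u(x,w) := (x, w+\chi(\alpha^{-x}u)) \quad (u \in \cR). $$
Fix a large $n$ obeying \eqref{disc}. Choose a multiple $r$ of $Q$ such that $n$ steps of $\nu$, or of the projection of $\mu$ to $\Z$, always move a distance less than $r$. For $R>4r$, consider the set of sites
$$\Sigma := \{ jR+i : -2r \leq i,j < 2r\}.$$

We claim that we can choose $R$, $\chi$, and finitely supported symmetric probability measures $\kappa_1,\dots,\kappa_k$ on $\cR$ so that the following hold at every site $x=jR+i \in \Sigma$, to any desired accuracy:
\begin{itemize}
\item[(A)] each element of the support of $\mu$ changes $w$ by an amount close to $0$;
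\item[(B)] if $u$ has law $\kappa_l$, then the law of $\chi(\alpha^{-x}u)$ is weakly close to $\delta_0$ when $j \bmod Q \in \mathcal{C}$, and to Haar measure on the $l$-th factor of $\Omega^k$ otherwise.
\end{itemize}

Let $\xi$ be Haar distributed in $\Hom(\cR,\Omega)$, which is a finite power of the Pontryagin dual of $\cR$. Each $\xi(\alpha^{-x})$ is uniform on $\Omega$, and the law of the block $\xi_j := (\xi(\alpha^{-jR-i}))_{-2r \leq i<2r}$ does not depend on $j$ or $R$. The blocks become jointly independent as $R \to \infty$. Indeed, in terms of Fourier coefficients, this says that for fixed $\beta_j \in \cR$, not all zero, the sum $\sum_j \beta_j \alpha^{-jR}$ is non-zero for large $R$. That holds because a non-zero Laurent polynomial has only finitely many roots.

Take a continuous even function $h \geq 0$, supported near $0$, with $h(0)>0$. Weight the law of $\xi$ by the product of the $h(\xi_j)$ over those $-2r \leq j<2r$ with $j \bmod Q \in \mathcal{C}$, and normalise. For large $R$ we obtain a symmetric law under which $\xi(\alpha^{-x})$ is close to $0$ on those blocks, and nearly uniform at the other sites of $\Sigma$. Fix such an $R$.

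For almost every $\chi$, the map $u \mapsto \chi(u\, \cdot)$ has dense image in $\Hom(\cR,\Omega^k)$. To see this, write $\chi$ as a tuple of characters $\chi_i$. If the image is not dense, there is a non-zero tuple $(\beta_i)$ in $\cR$ with $\sum_i \chi_i(\beta_i u)=0$ for all $u$. For each of the countably many tuples, this forces $\chi$ to annihilate a fixed infinite subgroup, which has probability zero.

We may therefore take such a $\chi$ close enough to $0$ that (A) holds. To get (B), place the weighted law in the $l$-th factor of $\Hom(\cR,\Omega^k)$, and approximate it by a finitely supported symmetric measure on the dense image.

\emph{Step 3: conclusion.} Put $\Lambda := \|\nu\| + \sum_l \lambda_l$ and
$$ \mu' := \Big(1-\frac{\Lambda}{n}\Big)\mu + \frac1n \sum_z \nu(z) \delta_{\tau^{Rz}} + \frac1n \sum_l \lambda_l \kappa_l, $$
so that $\|\mu'-\mu\|_1 \leq 2\Lambda/n$. Define $F(jR+i,w) := f(j,w)$ on $\Sigma \times \Omega^k$, and $F:=0$ elsewhere. Then $\|F\|_1 = 16r^2$.

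A $\mu'$-walk started at a site with $-r \leq i,j<r$ remains over $\Sigma$ for $n$ steps. By (A), (B), the continuity of $f$ and induction on $s$, the value $\A_{\mu'}^s F(jR+i,w)$ at such a site is uniformly as close as we wish to $(I+\mathcal{L}/n)^s f(j,w)$, for all $s \leq n$. By \eqref{disc}, we can thus arrange that $\max_s \A_{\mu'}^s F > k/4$ on a set of measure at least $r^2$. Transference gives $C(\mu') \geq k/64$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
The conclusion passes from a quotient to the group, by lifting and symmetrising the measure. It also passes from a subgroup $\Gamma_0$ to the group, because every $\Gamma_0$-system is a $\Gamma_0$-factor of the co-induced $\Gamma$-system. So it suffices to find a subquotient to which Theorem \ref{main} applies, or to which Proposition \ref{affine} and Lemma \ref{diverge} apply.

By the Tits alternative \cite{tits}, $\Gamma$ is virtually solvable or contains a free group of rank two. The latter surjects onto the Heisenberg group. If $\Gamma$ is virtually nilpotent, we apply Theorem \ref{main} to a subgroup of finite index.

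In the remaining case we use a theorem of Groves \cite{groves}, in the form given by Breuillard \cite{breuillard}: a finitely generated solvable group that is not virtually nilpotent has a finite index subgroup with a homomorphism to the affine group of a field, whose image is not virtually nilpotent. This image is finitely generated and not virtually abelian. Hence it contains a non-trivial translation, and an element whose linear part $\alpha$ has infinite order. After conjugation these are $z \mapsto z+1$ and $z \mapsto \alpha z$. They generate the group of Proposition \ref{affine}, with $\cR$ the ring generated by $\alpha^{\pm 1}$.
\end{proof}

\section{The case of a finite second moment}

Finally we prove Theorem \ref{second}. Let $\Gamma$ have polynomial growth, and let $B_r := \{|g| \leq r\}$. We use two standard facts, for which see \cite{vsc} and \cite{hsc}. First, there is an integer $D$ such that $\# B_r$ is comparable to $r^D$ for $r \geq 1$. Second, every symmetric generating probability measure obeys Varopoulos' bound
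\begin{equation}\label{varo}
\|\mu^{*s}\|_\infty \leq C_\mu s^{-D/2} \qquad (s \geq 1).
\end{equation}
The following tail estimate uses the forward-backward martingale decomposition of Lyons and Zheng \cite{lz}.

\begin{lemma}\label{tail}
Let $R \geq 1$, and let $q$ be a symmetric probability measure on $B_R$ with $\sum_g |g|^2 q(g) \leq \sigma^2$. Then for all $s \leq R^2$ and $r \geq 0$,
$$q^{*s}(\{|g| \geq r\}) \leq C e^{-r/(2R)},$$
where $C$ depends only on $\Gamma$, its word metric, and $\sigma$.
\end{lemma}

\begin{proof}
Let $X_0,\dots,X_s$ be the walk that multiplies on the right by independent samples from $q$. It is reversible with respect to counting measure. Put $h(x) := \sum_g q(g)(|xg|-|x|)$, so that $|h| \leq R$, and
$$ M := |X_s|-|X_0| - \sum_{i=0}^{s-1} h(X_i), \qquad M^* := |X_0|-|X_s| - \sum_{i=1}^{s} h(X_i). $$
Then $M$ is a sum of martingale differences bounded by $2R$, each of conditional variance at most $\sigma^2$. So $\E_x e^{\pm M/R} \leq (1+C\sigma^2/R^2)^s \leq C$ for every starting point $x$. The same holds for $M^*$ and the reversed walk.

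Since $|X_s|-|X_0| \leq (M-M^*)/2+R$, reversibility and the Cauchy--Schwarz inequality give
$$ \sum_{x \in A} \E_x \big[ 1_{X_s \in A'}\, e^{(|X_s|-|X_0|)/R} \big] \leq C (\# A \cdot \# A')^{1/2} $$
for finite sets $A,A'$. Take $A=B_R$ and $A'=B_{r+2R}$. If $x \in A$ and $r \leq |g|<r+R$, then $xg \in A'$ and $|xg|-|x| \geq r-2R$. Hence
$$q^{*s}(\{r \leq |g|<r+R\}) \leq C e^{-r/R} (2+r/R)^{D/2},$$
and we sum over shells.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Constants may now depend on $\mu$. Let $R$ be a power of two, and split $\mu = q+b$, where $q := \mu 1_{B_R}$. Put $\eps_R := R^2 \|b\|$. The second moment hypothesis gives $\sum_R \eps_R<\infty$.

Let $\Phi_R(g) := R^{-D} e^{-|g|/(4R)}$, so that $\|\Phi_R\|_1 \leq C$. We claim that
\begin{equation}\label{trunc}
q^{*s} \leq C \Big( \frac{R^2}{s+1} \Big)^{D/2} \Phi_R \qquad (0 \leq s \leq R^2).
\end{equation}
This is trivial for $s \leq 1$. Otherwise write $s=s_1+s_2$ with $s_1,s_2 \geq s/3$. In any factorisation $g=g_1g_2$, one of the factors has length at least $|g|/2$. To that factor apply Lemma \ref{tail}, for the measure $q+\|b\|\delta_1 \geq q$, and to the other apply \eqref{varo}. This gives \eqref{trunc}.

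Now let $R^2/4<n \leq R^2$, and expand according to the number $k$ of large jumps:
$$ \mu^{*n} = q^{*n} + \sum_{k \geq 1}\ \sum_{s_0+\dots+s_k=n-k} q^{*s_0} * b * q^{*s_1} * \dots * b * q^{*s_k}. $$
The first term is at most $C\Phi_R$. In every other term there is an $i$ with $s_i+1 \geq n/(k+1)$, and then $q^{*s_i} \leq C(k+1)^{D/2} \Phi_R$. We sum freely over the remaining exponents. Writing $U := \sum_{0 \leq s<R^2} q^{*s}$, we obtain $\mu^{*n} \leq C\Phi_R + C E_R$, where
$$ E_R := \sum_{k \geq 1} (k+1)^{D/2} \sum_{i=0}^k (U*b)^{*i} * \Phi_R * (b*U)^{*(k-i)} $$
does not depend on $n$.

Since $\|U\|\, \|b\| \leq \eps_R$, we have $\|E_R\|_1 \leq C\eps_R$ as soon as $\eps_R \leq 1/2$. This excludes only finitely many $R$, and hence only finitely many $n$. Consequently there is a single non-negative $E \in \ell^1(\Gamma)$ such that
$$ \sup_n \mu^{*n} * f \leq C \sup_R \Phi_R * f + E*f $$
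for all $f \geq 0$. The first term is bounded by a multiple of the Hardy--Littlewood maximal function for the right-invariant word metric. That metric is doubling, so this maximal function is of weak type $(1,1)$. Thus $C(\mu)<\infty$.

Transference gives the maximal inequality in every $\Gamma$-system. Convergence for all $f \in L^1$ follows, since by Theorem \ref{pet} it holds on the dense subspace $L^\infty$.
\end{proof}

\end{document}
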